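\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\ang}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The monodromy of $F$-isocrystals with prescribed decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth variety over a perfect field of characteristic $p$. To a convex function $h$ we attach a coordinate-free condition on $F$-isocrystals on $X$, called $h$-decay. Linear $h$ gives overconvergence and $h(n)=p^{rn}-1$ gives $r$-log-decay. We prove that a unit-root $F$-isocrystal has $h$-decay if and only if the ramification of its monodromy representation modulo $p^n$ grows no faster than $h$. This extends Kramer-Miller's theorem on curves over finite fields to all dimensions and all rates of decay. We also show that the Frobenius alone detects $r$-log-decay exactly when $r\geq1$, and the connection alone exactly when $r\leq 1$. For $r\geq 1$ we extend the ramification criterion to $F$-isocrystals with constant integral slopes.
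\end{abstract}

\section{Introduction}

\subsection{Unit-root $F$-isocrystals and ramification}
Let $k$ be a perfect field of characteristic $p>0$ and put $W=W(k)$. Let $X$ be a smooth connected quasi-projective variety over $k$ of dimension $m\geq1$. Katz and Crew \cite{Katz1,Crew} constructed an equivalence $\rho\mapsto D(\rho)$ from $p$-adic representations of $\pi_1(X)$ to unit-root convergent $F$-isocrystals on $X$. The overconvergent objects correspond to the representations with finite monodromy at infinity (see \cite{Tsuzuki} for curves and \cite{KedSwan,Shiho} in general). Representations of geometric origin often have infinite monodromy. Their $F$-isocrystals satisfy a weaker condition, logarithmic decay, which goes back to Dwork and Sperber \cite{DS}.

For curves over a finite field, Kramer-Miller \cite{KM1} identified $r$-log-decay with the bound $O(p^{rn})$ on the ramification breaks of $\rho$ modulo $p^n$. He asked for a version of the theory that needs no local parameters and works in higher dimension. In \cite{KM3} he used a definition through alterations and \'etale maps to affine space, and asked whether it is intrinsic. The monodromy theorems of \cite{KM2,KM3} concern rank one. In this article we give an intrinsic definition and prove the correspondence in every rank and dimension, for every rate of decay.

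\subsection{$F$-isocrystals with prescribed decay}
A \emph{gauge} is a convex function $h:\Z_{\geq0}\to\mathbb{R}$ with $h(0)=0<h(1)$. For a sequence $a_n$ we write
\[a_n\preceq h\quad\text{if there is an integer $c\geq1$ with $a_n\leq c\,h(n+c)$ for all $n$.}\]
A superscript $\dagger$ refers to the gauge $h(n)=n$. A superscript $r>0$, and the term $r$-log-decay, refer to $h(n)=p^{rn}-1$. We always choose a stable lattice, so that $\rho$ takes values in $GL_d(\Z_p)$. Another lattice shifts $n$ by a bounded amount, which does not affect the conditions below.

\subsubsection{The local correspondence}
Let $F=k((T))$ and let $\Oo_\E$ be the $p$-adic completion of $W((T))$. For $f\in\Oo_\E$ let $\deg_nf$ be minus the $T$-adic order of $f$ modulo $p^{n+1}$. Put
\[\Oo_{\E^h}=\{f\in\Oo_\E\mid \deg_nf\preceq h\},\qquad \E^h=\Oo_{\E^h}[1/p].\]
For a representation $\rho$ of $G_F$, let $\mu_n(\rho)$ be the largest upper ramification break of $\rho$ modulo $p^{n+1}$. We take it to be $0$ if there is no wild ramification.

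\begin{theorem}\label{local}
For every gauge $h$, unit-root $(\phi,\nabla)$-modules over $\E^h$ are equivalent to the category $\Rep^h$ of $p$-adic representations of $G_F$ with $\mu_n(\rho)\preceq h$. The equivalence is compatible with Fontaine's functor $D$ \cite{Fontaine}.
\end{theorem}

The case $h(n)=n$ recovers Tsuzuki's theorem, by Corollary \ref{growth}(b). The case of finite $k$ and $h(n)=p^{rn}-1$ is \cite[Theorem 1.2]{KM1}.

\subsubsection{The global correspondence}
A \emph{lift} of a smooth affine variety is a Monsky--Washnitzer algebra $R^\dagger$ over $W$ lifting its coordinate ring, with a Frobenius lift $\sigma$. Let $R$ be its $p$-adic completion and define
\[R^h=\Big\{\sum_{n\geq0}p^nf_n(a_1,\dots,a_s)\ \Big|\ s\geq1,\ a_i\in R^\dagger,\ f_n\in W[t_1,\dots,t_s],\ \deg f_n\preceq h\Big\}.\]
A convergent $F$-isocrystal is a $(\phi,\nabla)$-module over $R[1/p]$. An \emph{$h$-model} is a descent of it to $R^h[1/p]$. An $F$-isocrystal on $X$ has \emph{$h$-decay} if it has an $h$-model on each member of an affine open cover.

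We measure ramification in two ways. Fix a normal projective compactification $\bar X$ of $X$ and an ample line bundle $\mathcal L$ on it. An \emph{arc} is a $k$-morphism $\gamma:\Spec k'((t))\to X$, where $k'$ is any algebraically closed extension of $k$. Its \emph{height} $\hgt(\gamma)$ is the length of the inverse image of $\bar X-X$ in $\Spec k'[[t]]$. Next, let $\bar X_n$ be the normalization of $\bar X$ in the cover cut out by $\rho$ modulo $p^{n+1}$, and let $d_n$ be its degree over $\bar X$. Put
\[\kappa_n=(K_{\bar X_n}\cdot\mathcal L^{m-1})/d_n .\]
For a tower of geometrically connected curves of genus $g_n$ this is $(2g_n-2)/d_n$.

\begin{theorem}\label{global}
Let $h$ be a gauge and let $\rho$ be a $p$-adic representation of $\pi_1(X)$. The following are equivalent.
\begin{enumerate}
\item $D(\rho)$ has $h$-decay.
\item The pullback of $D(\rho)$ to any smooth affine variety has an $h$-model, for any lift.
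\item For each arc $\gamma$ we have $\mu_n(\gamma^*\rho)\preceq h$.
\item There is an integer $c\geq 1$ with $\mu_n(\gamma^*\rho)\leq c\,h(n+c)\hgt(\gamma)$ for all $n$ and all arcs $\gamma$.
\item $\kappa_n\preceq h$.
\end{enumerate}
These conditions may be checked after pullback along any dominant morphism of smooth varieties. If $X$ is affine, the category $\Rep^h$ of such representations is equivalent to the category of unit-root $(\phi,\nabla)$-modules over $R^h[1/p]$.
\end{theorem}

In particular, $h$-decay of a unit-root $F$-isocrystal can be checked on an alteration. By (5) it is decided at the generic points of the boundary divisors of a single compactification.

\subsubsection{One structure at a time}
In the next two theorems we also allow $X=\Spec F$. Say that \emph{the Frobenius} of an $F$-isocrystal has $r$-log-decay if the underlying $\phi$-module descends to $R^r[1/p]$ on each member of an affine cover, for some lift. Define the same notion for \emph{the connection}.

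\begin{theorem}\label{one}
Let $M$ be a unit-root $F$-isocrystal on $X$.
\begin{enumerate}
\item[(a)] If $r\geq1$ and the Frobenius of $M$ has $r$-log-decay, then $M$ has $r$-log-decay.
\item[(b)] If $r\leq1$ and the connection of $M$ has $r$-log-decay, then $M$ has $r$-log-decay. If moreover $r<1$, then $M$ is overconvergent.
\item[(c)] Both ranges are optimal. There is an $M$ of rank one on $\Aff^1$ with overconvergent Frobenius which has $r$-log-decay for no $r<1$. For $r>1$ the connection of \emph{every} $M$ has $r$-log-decay.
\end{enumerate}
\end{theorem}

For rank one and $r<1$, part (b) is proved in \cite{KM3} on products of copies of $\mathbb G_m$ and $\Aff^1$. A statement like (a) is mentioned without proof in \cite{KM1}, with no restriction on $r$.

\subsubsection{Integral slopes}
An $F$-isocrystal $M$ with constant Newton polygon has a slope filtration (\cite{Katz2}, \cite[\S4]{KedNotes}). If the slopes are integers, the graded pieces are Tate twists of unit-root objects $D(\rho_1),\dots,D(\rho_l)$.

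\begin{theorem}\label{slopes}
Let $X$ be affine and $r\geq1$. Let $M$ be a convergent $F$-isocrystal on $X$ with constant Newton polygon and integral slopes. Then $M$ has an $r$-model if and only if all the $\rho_i$ lie in $\Rep^r$. Morphisms between such $F$-isocrystals preserve their $r$-models.
\end{theorem}

Thus no condition on the extension classes is needed. The criterion is false for $r<1$, and it is false for every $r$ if half-integral slopes are allowed (\S\ref{counter}). We do not treat varying Newton polygons.

\subsection{Outline and earlier work}
Sections \ref{rings} and \ref{modules} set up the rings $R^h$ and their modules. Section \ref{ram} reduces the measurement of ramification to a single generic arc. It uses the description of breaks by splitting discs, as in Abbes--Saito \cite{AS}. The comparison of arcs there is an elementary case of the semicontinuity results of Hu \cite{Hu}. Section \ref{normal} passes from decay to ramification by putting the Frobenius in a normal form. The break formula proved there is classical in rank one (see \cite{KW}). Abrashkin \cite{Abr} relates ramification to the connection for Galois groups of nilpotence class less than $p$.

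Section \ref{periods} contains the converse, which is the main step. We construct a global basis from the ordinary part of a Dwork operator, and bound its periods in terms of differents. The projection used there is of the kind found in \cite{CC}. Sections \ref{proofs}--\ref{sectionslopes} complete the proofs.

We use no result of \cite{KM1}. The argument given there for passing from decay to ramification involves only the Frobenius. By Theorem \ref{one}(c), the connection is indispensable when $r<1$.

\section{Rings with prescribed decay}\label{rings}

\subsection{Degrees}
We use three kinds of ring $B$ with functions $\deg_n:B\to\mathbb R\cup\{-\infty\}$.
\begin{itemize}
\item $P=W\ang{t_1,\dots,t_s}$, where $\deg_n$ is the total degree modulo $p^{n+1}$.
\item $\Oo_\E$, as above.
\item $W(L)$, for a perfect field $L\supset k$ with a valuation $v$ trivial on $k$. Here $\deg y=-v(y)$ and $\deg_n\sum p^i[y_i]=\max_{i\leq n}\deg y_i$.
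\end{itemize}
In each case $\deg_n(f+f')\leq\max(\deg_nf,\deg_nf')$, and
\[\deg_n(ff')\leq\max_{i+j=n}(\deg_if+\deg_jf'),\qquad \deg_{n+1}(pf)=\deg_nf.\]
For matrices we take the maximum over the entries.

Let $g$ be nondecreasing and superadditive with $g(0)=0$, for example a gauge. Put $|f|_g=\sup_n(\deg_nf-g(n))$. Then
\[|ff'|_g\leq|f|_g+|f'|_g,\qquad |p^jf|_g\leq|f|_g-g(j).\]
So $B_g=\{f:|f|_g\leq0\}$ is a $p$-adically closed subring. A matrix over $B_g$ that is congruent to $1$ modulo $pB$ is invertible over $B_g$.

Put $B^h=\{f:\deg_nf\preceq h\}$. Since $c(h(n+c)-h(c))$ is a gauge, $f\in B^h$ if and only if $|f|_g<\infty$ for some gauge $g\preceq h$. If also $\deg_0f\leq0$, we can arrange $f\in B_g$ by scaling $g$.

\begin{lemma}\label{ringlemma}
\begin{enumerate}
\item[(a)] If $Y\in GL_d(B)$ has entries in $B^h$, then so does $Y^{-1}$.
\item[(b)] If $f\in P^h$ and $a_1,\dots,a_s\in B^h$, then $f(a)\in B^h$.
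\item[(c)] For a lift, $R^h$ is the image of $P^h$ under any surjection $P^\dagger\to R^\dagger$. It satisfies (b), and it is stable under $\sigma$ and the derivations of $R^\dagger$. We have $R^h\cap pR=pR^h$, and $1+pR^h$ consists of units.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), choose $Z$ of bounded degree with $ZY\equiv1$ modulo $p$. Then $ZY\in GL_d(B_g)$ for some gauge $g\preceq h$.

For (b), choose $g\preceq h$ and $c\geq1$ with $|f|_g,|a_i|_g\leq c$. Write $f=\sum p^nf_n$ with polynomials $f_n$ of degree at most $c+g(n)$. Then $|p^nf_n(a)|_{cg}\leq c^2$ for all $n$.

The first two claims of (c) follow from (b). Stability follows from the definition and the chain rule. If $\sum p^nf_n(a)\in pR$, then $f_0(a)\in pR^\dagger$ and we may divide term by term. Finally, apply (b) to $\sum(-pt)^n$.
\end{proof}

We refer to \cite{vdP} for the basic facts on lifts. They exist, the algebra $R^\dagger$ is unique up to isomorphism, and it is the weak completion of a smooth $W$-algebra. Morphisms and finite \'etale covers lift. A lift of $\Spec F$ means $R=\Oo_\E$ with a Frobenius given by substituting an element $\sigma(T)\in\Oo_{\E^\dagger}$.

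\subsection{Two kinds of Frobenius equation}
The \emph{standard lifts} are $R=W\ang{x_1,\dots,x_m}$, and $R=\Oo_\E$ with $x=T^{-1}$, in both cases with $\sigma(x_i)=x_i^p$. Put $\theta_i=x_i\partial/\partial x_i$. Every $f\in R$ is uniquely $\sum x^\alpha\sigma(f_\alpha)$ with $0\leq\alpha_i<p$, and we set $\psi(f)=f_0$. Then
\[\psi(\sigma(f)f')=f\psi(f'),\qquad\deg_n\sigma f=p\deg_nf,\qquad\deg_n\psi f\leq p^{-1}\deg_nf.\]

\begin{lemma}\label{contract}
Let $R$ be a standard lift. If a vector $z$ over $R$ satisfies $z=a+\psi(bz)$, with $a$ and $b$ over $R^h$, then $z$ is defined over $R^h$.
\end{lemma}
\begin{proof}
Take $g\preceq h$ and $c\geq0$ with $|a|_g,|b|_g\leq c$. Suppose $\deg_lz\leq c+g(l)$ for $l<n$. Then $\deg_nz\leq\max\big(c+g(n),(c+\deg_nz)/p\big)$. As $\deg_nz<\infty$, this gives $\deg_nz\leq c+g(n)$.
\end{proof}

\begin{lemma}\label{recursion}
Let $B$ be $P$ or $\Oo_\E$, with any overconvergent Frobenius lift $\sigma$, and let $q\geq p$. Let $C_0\leq C_1\leq\cdots$, with $C_0$ large enough in terms of $\sigma$. Let $Q_j$ be polynomial maps whose coefficients satisfy $\deg_l\leq C_jq^l$ for all $l$. Then the unique sequence of vectors over $B$ with
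\[z_j=Q_j(pz_j,\ p\sigma z_{j+1})\qquad(j\geq0)\]
satisfies $\deg_nz_0\leq2C_nq^n$.
\end{lemma}
\begin{proof}
There is a constant $c$ with $\deg_l\sigma f\leq\max_{i\leq l}(p\deg_if+c(l-i))$ for all $f$. Assume $C_0\geq c$. Put $C=C_n$ and $g(l)=C(q^l-1)$. We show by induction on $l$ that $\deg_lz_j\leq C+2g(l)$ for $l+j\leq n$. We have
\[p(C+2g(i))\leq2g(i+1)\quad\text{and}\quad ci\leq g(i).\]
So, by the inductive hypothesis, $pz_j$ and $p\sigma z_{j+1}$ lie in $B_{2g}$ modulo $p^{l+1}$. The coefficients of $Q_j$ have $|\cdot|_{2g}\leq C$, and the claim follows.
\end{proof}

\begin{corollary}\label{expand}
Let $R^\dagger$ be any lift and $r\geq1$. If a vector $z$ over $R$ satisfies $z=Q(pz,p\sigma z)$ for a polynomial map $Q$ over $R^r$, then $z$ is defined over $R^r$. For $r\geq2$ the same holds with $\sigma^2$ in place of $\sigma$.
\end{corollary}
\begin{proof}
In the global case, lift $\sigma$ to $P^\dagger$ and $Q$ to $P^r$. The solution over $P$ maps to $z$ by uniqueness. Now apply the lemma with $q=p^r$. Its proof works for $\sigma^2$ when $q\geq p^2$.
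\end{proof}

\section{$(\phi,\nabla)$-modules over $R^h$}\label{modules}

A \emph{$(\phi,\nabla)$-module} over $R[1/p]$ or $R^h[1/p]$ is a finite projective module with an integrable connection and a horizontal isomorphism $\phi:\sigma^*M\to M$. We call it unit-root if it is so over $R[1/p]$.

\begin{lemma}\label{bases}
Let $M^h$ be a finite projective $R^h[1/p]$-module and let $e$ be a basis of $M^h\otimes_{R^h}R$. Then $M^h$ has a basis $eU$ with $U\in1+p^2M_d(R)$.
\end{lemma}
\begin{proof}
By density we can choose such a $U$ with $eU$ in $M^h$. The quotient of $M^h$ by the span of $eU$ is finitely generated and vanishes after tensoring with $R$. By density and Lemma \ref{ringlemma}(c), no proper ideal of $R^h[1/p]$ generates $R[1/p]$. So the quotient is zero.
\end{proof}

\begin{lemma}\label{retract}
Let $X$ be smooth, affine and connected. There are maps $X\xrightarrow{i}X'\xrightarrow{\pi'}X$ with composite the identity, and a finite \'etale map $\pi:X'\to\Aff^N$. The maps $i,\pi'$ have lifts whose composite is the identity.
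\end{lemma}
\begin{proof}
Embed a smooth affine lift $\mathcal X$ in $\Aff^N_W$. Split the tangent sequence, so that the normal bundle becomes a subbundle of $\mathcal X\times\Aff^N$. On it, the map $(x,v)\mapsto x+v$ is \'etale along the zero section, hence on an affine neighbourhood of that section. Let $X'$ be the special fibre of this neighbourhood. An affine variety in characteristic $p$ with an \'etale map to $\Aff^N$ also has a finite \'etale one \cite[Proposition 5.2.1]{Achinger}.
\end{proof}

We write $M^\sharp=\pi_*\pi'^*M$, and likewise $\rho^\sharp$. Then $M$ is a direct summand of $(\pi i)^*M^\sharp$.

\begin{proposition}\label{pullback}
Pullback preserves $h$-models, for any lifts of source and target, along
\begin{itemize}
\item a morphism of smooth affine varieties,
\item a morphism from $\Spec k'((t))$ to a smooth affine variety, with $k'\supset k$ perfect,
\item a continuous extension $k((T))\to k'((t))$ over $k$.
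\end{itemize}
In particular, the category of $h$-models does not depend on the lift. Direct image along a finite \'etale map to $\Aff^N$ also preserves $h$-models.
\end{proposition}
\begin{proof}
Lift the morphism to $f:R^\dagger\to R'^\dagger$. In the second case this uses that $\Oo_{\E^\dagger}$ is henselian \cite[Proposition 2.2]{Matsuda}. The Frobenius of the pullback is built from the Taylor isomorphism for the pair $(\sigma'f,f\sigma)$. So it suffices to show that, for such maps $f_1\equiv f_2$ modulo $p$, the Taylor isomorphism $f_1^*M\cong f_2^*M$ is defined over $R'^h[1/p]$. Using $\phi^b$ we may replace $f_i$ by $f_i\sigma^b$. Since $\sigma(y)\equiv y^p$, we may therefore assume $f_1\equiv f_2$ modulo $p^b$, with $b$ as large as we like. The question now concerns only the connection.

In the first two cases, Lemma \ref{retract} lets us assume that $R^\dagger$ has \'etale coordinates $x_i$. Choose generators $e$ of the model and write $\nabla_{\partial_i}e=e\Gamma_i$, with $p^a\Gamma_i$ over $R^h$. Lift $p^a\Gamma_i$ and $\partial_i$ to $P^h$. For a suitable gauge $g\preceq h$, each operator $p^a(\partial_i+\Gamma_i)$ raises $|\cdot|_g$ by at most a constant $c$. Hence $p^{a|\alpha|}\nabla^\alpha e=e\Gamma_\alpha$ with $\Gamma_\alpha$ over $P$ and $|\Gamma_\alpha|_g\leq c|\alpha|$. Take $b=a+2$. The Taylor isomorphism is given by the series
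\[\sum_\alpha\frac{p^{2|\alpha|}}{\alpha!}\,\Gamma_\alpha(t)\,y^\alpha,\qquad t\mapsto f_2(t),\quad y\mapsto\frac{f_1(x)-f_2(x)}{p^b}.\]
Its $\alpha$-th term is divisible by $p^{|\alpha|}$, so it has $\deg_n\leq g(n)+(c+1)n$. Lemma \ref{ringlemma} finishes the argument.

In the third case write $f_i(T)=t^\ell w_i$, where $w_i$ is a unit of $(\Oo_{\E})_{g'}$ and $g'\preceq h$ is a gauge with $g'\geq \ell g$. Then $|f_i(y)|_{g'}\leq \ell|y|_g$ for all $y$, and the same estimate applies directly.

For direct images take $R'^\dagger$ finite \'etale over $P^\dagger$. A polynomial of degree $j$ in a set of module generators is a combination of those generators, with coefficients of degree at most $j$ in the structure constants. So $R'^h=R'^\dagger\otimes_{P^\dagger}P^h$, which proves the claim.
\end{proof}

The proof applies equally to Frobenius lifts that are only defined on $R^h$. So Theorems \ref{local} and \ref{global} hold for those too.

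\begin{proposition}\label{ff}
If $M$ is unit-root, every $\phi$-invariant element of $M$ lies in every $h$-model. Hence morphisms of unit-root objects preserve $h$-models, and a direct summand of a unit-root object with an $h$-model has one too.
\end{proposition}
\begin{proof}
An invariant $v$ gives an invariant $\pi'^*v$ of $M^\sharp$, and $v=i^*\pi'^*v$. So we may assume that the lift is standard. The lattice of $M$ is then free, by the Quillen--Suslin theorem modulo $p$. By Lemma \ref{bases}, the model has a basis with Frobenius matrix $A\in GL_d(R^h)$. After scaling, the coordinate vector $z$ of $v$ is integral. It satisfies $z=\psi(A^{-1}z)$, so Lemma \ref{contract} applies. The remaining claims follow by considering $\operatorname{Hom}(M,M')$.
\end{proof}

\section{Ramification theory}\label{ram}

\subsection{Breaks and differents}
We recall some consequences of \cite[Chapters III and IV]{Serre}. The upper numbering on $G_F$ is unchanged by extension of the constants and by purely inseparable extension. Let $F'/F$ be finite Galois, with ramification index $e$ and largest break $\nu$. Then $G_F^u\cap G_{F'}=G_{F'}^{u'}$ with $u\leq u'\leq eu$. So the breaks $\mu_n$ of $\rho$ and $\mu_n'$ of $\rho|_{G_{F'}}$ satisfy
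\begin{equation}\label{change}
\mu_n'\leq e\mu_n,\qquad\mu_n\leq\max(\nu,\mu_n').
\end{equation}

Let $L/K$ be a finite separable extension of complete discretely valued fields. Write $\delta(L/K)$ for the valuation of its different, normalized on $K$. For an extension $K'/K$ of such fields, $\Oo_L\otimes\Oo_{K'}$ is an order of $L\otimes K'$. Therefore the different of $LK'/K'$ divides that of $L/K$. In particular, $\delta$ is subadditive on composita. If the residue field is perfect and $L/K$ has Galois group $G$ and largest break $\mu$, then
\begin{equation}\label{diff}
\delta(L/K)=\int_{-1}^\infty\big(1-|G^u|^{-1}\big)\,du,\qquad\text{so}\qquad\mu/2\leq\delta(L/K)\leq\mu+1.
\end{equation}

\subsection{Breaks and Taylor series}
Let $k$ be algebraically closed, let $F=k((t))$ with $v(t)=1$, and let $L/F$ be finite Galois with largest break $\mu$. The map $f(t)\mapsto f(t(1+s))$ extends uniquely to a homomorphism $\tau:L\to L[[s]]$ that is the identity modulo $s$.

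\begin{lemma}\label{taylor}
\begin{enumerate}
\item[(a)] The coefficient of $s^j$ in $\tau(z)$ has valuation at least $v(z)-j\mu$.
\item[(b)] Let $b\geq0$. If $\tau(z)$ converges on $v(s)>b$ for all $z$ in a set of generators of $L/F$, then $\mu\leq b$.
\end{enumerate}
The same holds with $s$ replaced by $(1+s)^{-1}-1$.
\end{lemma}
\begin{proof}
Write $L=k((u))$ and $t=f(u)$. Put $Q(w)=f(u(1+w))/f(u)-1\in\Oo_L[[w]]$, and let $w(s)$ be the inverse series. Then $\tau(u)=u(1+w(s))$. Modulo $u$ we have $Q=(1+w)^{[L:F]}-1$. So $Q$ is a unit times $\prod_\xi(w-w_\xi)$, where $\xi$ runs over the wild inertia group and $w_\xi=\xi(u)/u-1$.

Let $\lambda$ be the largest $v(w_\xi)$ with $\xi\neq1$, or $0$ if there is none. Herbrand's formula gives $\sum_\xi\min(\lambda,v(w_\xi))=\mu$. Thus $Q$ maps the disc $v(w)>\lambda$ isomorphically onto $v(s)>\mu$, and is injective on no larger disc. On $v(s)>\mu$ the function $\tau(z)$ has constant valuation $v(z)$. This proves (a).

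In (b), all of $\tau(L)$ converges on $v(s)>b$. So $\tau(u)$ is a unit there, and $w(s)$ takes values in the open unit disc. Its image is a disc around $0$ on which $Q$ is injective. Hence $b\geq\mu$. The last claim holds because the substitution preserves each disc $v(s)>b$.
\end{proof}

\subsection{The generic line}
Let $K$ be the completion of $k(x_1,\dots,x_m)$ for the valuation $v=-\deg$. Let $k'$ be an algebraic closure of $k(a_1,\dots,a_m,b_1,\dots,b_m)$, with independent variables $a_i,b_i$. The \emph{generic arc} $\eta$ of $\Aff^m$ is given by $x_i=a_i+b_i/t$. It induces an isometric embedding $K\to k'((t))$.

\begin{lemma}\label{generic}
Let $Z\to\Aff^m$ be a connected finite \'etale Galois cover, and let $L/K$ be the resulting extension. Let $\mu$ be the largest break of its pullback along $\eta$.
\begin{enumerate}
\item[(a)] We have $\mu/2\leq\delta(L/K)\leq m(\mu+2)$.
\item[(b)] Let $\gamma$ be an arc on which the $x_i$ have poles of order at most $\ell\geq0$. Then the largest break along $\gamma$ is at most $(\mu+1)\ell$.
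\end{enumerate}
\end{lemma}
\begin{proof}
Let $\partial^{[\alpha]}$ be the divided partial derivatives on $Z$ and put $s'=(1+s)^{-1}-1$. Along $\eta$ we have
\[\tau(z)=\sum_\alpha\partial^{[\alpha]}(z)\,(x-a)^\alpha s'^{|\alpha|}\qquad(z\in k(Z)).\]
The coefficient of $s'^j$ is a polynomial in the $a_i$ over $L$. Its coefficients in degree $j$ are the $\pm\partial^{[\alpha]}z$ with $|\alpha|=j$. The $a_i$ are algebraically independent over the residue field of $L$, so the valuation of this polynomial is the least valuation of a coefficient. Lemma \ref{taylor}(a) now gives, for every embedding of $k(Z)$ in $L$ over $k(x)$,
\begin{equation}\label{deriv}
v(\partial^{[\alpha]}z)\geq v(z)-|\alpha|\mu.
\end{equation}

The lower bound in (a) follows from (\ref{diff}) and the behaviour of differents under base change. For the upper bound, use the coordinates $1/x_1$ and $x_i/x_1$ at infinity. The dual derivations are $-x_1\sum x_i\partial_i$ and $x_1\partial_i$, and they lower $v$ by at most $\mu+2$. The normalization of $\mathbb P^m$ in $Z$ is smooth in codimension one, since $k$ is perfect. Take \'etale coordinates on it along a divisor at infinity. Their Jacobian with respect to our coordinates has valuation $-\delta(L/K)$, and this is at least $-m(\mu+2)$.

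For (b), let $z\in\Oo(Z)$ and let $c\geq0$ bound its poles at infinity. By (\ref{deriv}), the $i$-th coefficient of the characteristic polynomial of $\partial^{[\alpha]}z$ over $k[x]$ has degree at most $i(c+|\alpha|\mu)$. So along $\gamma$ the function $\partial^{[\alpha]}z$ has valuation at least $-\ell(c+|\alpha|\mu)$. Also $v(\tau x_i-x_i)\geq v(s)-\ell$. Therefore $\tau(z)=\sum\partial^{[\alpha]}(z)(\tau x-x)^\alpha$ converges for $v(s)>(\mu+1)\ell$. Apply Lemma \ref{taylor}(b).
\end{proof}

\section{From decay to ramification}\label{normal}

In the next two propositions $k$ is algebraically closed, $R=\Oo_\E$ is the standard lift with $x=T^{-1}$, and $\rho:G_F\to GL_d(\Z_p)$ is trivial modulo $p^2$.

A basis of the lattice of $D(\rho)$ is the same as a \emph{period matrix} $Y$. This is an invertible matrix over the completed maximal unramified extension of $R$, with $\xi(Y)=\rho(\xi)^{-1}Y$ for $\xi\in G_F$. We embed that ring in $W(F^{sep})$ compatibly with Frobenius, so that $x\mapsto[x]$. The Frobenius and connection matrices are $A=Y^{-1}\sigma Y$ and $\Gamma=Y^{-1}\theta Y$. They satisfy
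\begin{equation}\label{compat}
\Gamma A+\theta A=pA\,\sigma(\Gamma).
\end{equation}
Call the basis \emph{normal} if $A=1+\sum_{i>0,\ p\nmid i}A_ix^i$ with $A_i\in p^2M_d(W)$.

\begin{proposition}\label{normalbasis}
A normal basis exists. If $D(\rho)$ has an $h$-model, then the model has a normal basis.
\end{proposition}
\begin{proof}
Start from a basis with $A\equiv1$ modulo $p^2$, and choose a gauge $g$ with $A$ over $R_g$. If there is an $h$-model, Lemma \ref{bases} lets us take the basis in it, with $g\preceq h$.

Suppose that $A$ is normal modulo $p^n$, with $n\geq2$. Let $p^nC$ be the sum of the terms of $A-1$ whose exponent $i$ has $i\leq0$ or $p\mid i$. Then $\deg_0C\leq g(n)$. The map $z\mapsto z-z^p$ is surjective on $k[[T]]$, and modulo its image on $F$ we can replace $cx^{pi}$ by $c^{1/p}x^i$. So there is a matrix $Z$ over $W((T))$, with poles of order at most $g(n)/p$, such that $C+\sigma Z-Z$ has only positive exponents prime to $p$ modulo $p$. Put $U=1+p^nZ$. Both $U$ and $\sigma U$ lie in $GL_d(R_g)$, and $U^{-1}A\sigma(U)$ is normal modulo $p^{n+1}$. The product of these changes of basis converges in $GL_d(R_g)$.
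\end{proof}

\begin{proposition}\label{formula}
For a normal basis put $b_n=\max\{ip^{\,n-v_p(A_i)}\mid v_p(A_i)\leq n\}$. If this set is empty then $\mu_n(\rho)=0$. Otherwise
\[\mu_n(\rho)=b_n=\deg_n\Gamma.\]
\end{proposition}
\begin{proof}
If the set is empty, then $\rho$ is trivial modulo $p^{n+1}$, and we put $b_n=-\infty$. Note that $pb_l\leq b_{l+1}$ and $\deg_l(A-1)\leq b_l$.

\emph{The connection.} By (\ref{compat}) we have $\Gamma\equiv0$ modulo $p^2$ and
\[\Gamma=\sum_{j\geq0}(p\sigma)^j(-\theta A+Q),\qquad Q=(A-1)\,p\sigma(\Gamma)-\Gamma(A-1).\]
Suppose $\deg_l\Gamma\leq b_l$ for $l<n$. Then $\deg_lQ\leq2p^{-2}b_l\leq b_l/2$ for $l\leq n$. So $Q$ contributes at most $b_n/2$ to $\deg_n\Gamma$. The remaining part is $-\sum_{i,j}ip^j\sigma^j(A_i)x^{ip^j}$, and its $\deg_n$ is exactly $b_n$. Hence $\deg_n\Gamma=b_n$ by induction.

\emph{The break.} Put $b=b_n>0$ and normalize $\tau$ by $\tau(x)=x(1+s)$. We work with Witt vectors of length $n+1$ and write $V$ for the Verschiebung. The Witt components of $Y$ generate the field cut out by $\rho$ modulo $p^{n+1}$. The matrix $U=Y^{-1}\tau(Y)$ satisfies
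\begin{equation}\label{Ueq}
U\,\tau(A)=A\,\sigma(U),\qquad U\equiv1\bmod s.
\end{equation}
By iteration, this equation has only one solution in formal power series. By Lemma \ref{taylor} it suffices to show that $U$ converges on $v(s)>b$ but not on $v(s)\geq b$.

Let $\mathcal B$ be the ring of series in $F[[s]]$ converging on $v(s)\geq b$. Its Gauss valuation defines degrees on $W_{n+1}(\mathcal B)$, through the perfection of its fraction field. Put $g(0)=0$ and $g(l)=bp^{l-n}$ for $l\geq1$. This function is superadditive. In $W_{n+1}(\mathcal B)$ define, for $\epsilon>0$,
\[\mathcal R=\{f\mid\deg_lf\leq g(l)\text{ for }l\leq n\},\qquad I_\epsilon=\{f\mid\deg_lf\leq-\epsilon-g(n-l)\text{ for }l\leq n\}.\]
Then $I_\epsilon$ is an ideal of the ring $\mathcal R$, we have $\sigma I_\epsilon\subset I_{p\epsilon}$, and $A\in GL_d(\mathcal R)$.

Write $[1+s]^i-1=\sum_jV^j[c_{ij}]$ with $c_{ij}\in\mathbb F_p[s]$. The ghost components over $\Z[s]/(s^2)$ show that $c_{ij}\equiv is$ modulo $s^2$. Consider the term $A_i[x]^i([1+s]^i-1)$ of $\tau(A)-A$, and put $a=v_p(A_i)\geq2$. For $a\leq l\leq n$ its $\deg_l$ is at most $i-bp^{a-l}$, and $i\leq bp^{a-n}$. For $l<n$ this bound is at most
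\[-bp^{a-l}(1-1/p)\leq-2g(n-l).\]
For $l=n$ it is negative unless $ip^{n-a}=b$. This equality holds for exactly one $i$, the prime-to-$p$ part of $b$. For that $i$, the only contribution of degree zero comes from the linear term of $c_{i,n-a}$. We conclude that, for some $\epsilon>0$ and some nonzero $\beta\in M_d(k)$,
\[\tau(A)=A'+V^n(E),\qquad A'\equiv A\bmod I_\epsilon,\qquad E=\beta\,(x^bs)^{p^a}.\]

Put $U_0=1$ and $U_{j+1}=A\sigma(U_j)A'^{-1}$. Then $U_{j+1}-U_j$ has entries in $I_{p^j\epsilon}$. So the $U_j$ converge to a matrix $U'$ over $W_{n+1}(\mathcal B)$ with $U'A'=A\sigma(U')$. It is congruent to $1$ modulo $s$ and modulo $V$. Let $Z=-\sum_{j\geq0}\sigma^j(E)$, so that $\sigma Z-Z=E$. Then $U'+V^n(Z)$ solves (\ref{Ueq}), and hence equals $U$. The series $Z$ converges exactly on $v(s)>b$.
\end{proof}

\begin{corollary}\label{growth}
Let $k$ be perfect and let $\rho$ be any $p$-adic representation of $G_F$.
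\begin{enumerate}
\item[(a)] If $D(\rho)$ has an $h$-model, then $\mu_n(\rho)\preceq h$.
\item[(b)] Either inertia has finite image, or $\liminf p^{-n}\mu_n(\rho)>0$.
\item[(c)] If $\mu_n(\rho)\preceq h$, then $\max_{j\leq n}(n-j+1)\mu_j(\rho)\preceq h$.
\end{enumerate}
\end{corollary}
\begin{proof}
Extend the constants to $k^{alg}$, and let $F'$ be the field cut out by $\rho$ modulo $p^2$. Part (a) follows from Propositions \ref{pullback}, \ref{normalbasis} and \ref{formula} over $F'$, together with (\ref{change}). Over $F'$ we have $\mu'_{n+1}\geq p\mu_n'$, and all the $\mu_n'$ vanish only if $\rho|_{G_{F'}}$ is trivial. This gives (b). It also gives (c), since
\[(n-j+1)\mu_j\leq(n+1)\nu+p^{n-j}\mu_j'\leq(n+1)\nu+e\mu_n.\qedhere\]
\end{proof}

\section{Period rings and descent}\label{periods}

\subsection{Periods at the hyperplane at infinity}
Let $R=W\ang{x_1,\dots,x_m}$ be the standard lift, let $K$ be as in Lemma \ref{generic}, and put $T=1/x_1$. Let $S_K^+=\mathcal C[[T]]$, where $\mathcal C$ is the completion of $W[x_2/x_1,\dots,x_m/x_1]_{(p)}$. Let $S_K$ be the $p$-adic completion of $S_K^+[1/T]$. It contains $R$ and has residue field $K$. Let $S$ be the completion of its maximal unramified extension. The operators $\sigma$ and $\theta_i$ extend to $S$. So does $\psi$, because the $x_i$ form a $p$-basis of $K^{sep}$.

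The Frobenius gives a $G_K$-equivariant embedding $S\subset W(K^{alg})$. It sends $x_i$ to $[x_i]$ and $S_K^+$ into $W(\Oo_K)$. We use the degrees of $W(K^{alg})$. By induction on $n$, an element of $S_K$ has $\deg_n\leq0$ exactly when it lies in $S_K^++p^{n+1}S_K$. So $\deg_n$ differs by less than $1$ from the pole order in $T$ modulo $p^{n+1}$. Since $\sigma$ multiplies both by $p$, they are equal. In particular, $\deg_n$ restricts to the usual degree on $R$. On $S_K$ the $\theta_i$ do not raise degrees, and $\deg_n\psi f\leq p^{-1}\deg_nf$.

The union of the rings $\sigma^{-N}S$ is dense in $W(K^{alg})$. The maps $\psi^N\sigma^N$ on them extend to an $S$-linear projection
\[\pr:W(K^{alg})\to S.\]
It maps $W(K^{perf})$ to $S_K$ without raising degrees.

\begin{lemma}\label{trace}
Let $L/K$ be finite separable and let $\delta\geq\delta(L/K)$ be an integer. For $y\in L^{perf}$, both $\pr[y]$ and $\theta_i\pr[y]$ satisfy
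\[\deg_n\leq\deg y+3(n+1)\delta.\]
\end{lemma}
\begin{proof}
Let $e=(e_j)$ be a basis of $\Oo_L$ over $\Oo_K$, and let $(e_j^*)$ be its dual for the trace. Then $T^\delta e_j^*\in\Oo_L$. The element $\sum e_j\otimes T^\delta e_j^*$ kills the kernel of $\Oo_L\otimes\Oo_L\to\Oo_L$ and maps to $T^\delta$. So $T^\delta$ kills $\Omega_{\Oo_L/\Oo_K}$. Hence there is a square system $f$ of polynomials over $\Oo_K$ with $f(e)=0$ and with Jacobian matrix $f'(e)=T^\delta\cdot1$. Lift $f$ to $S_K^+$. By Hensel's lemma, $e$ lifts to a unique root $\tilde e$ over $W(K^{alg})$, and this root lies in $S\cap W(L)$.

Write $\tilde e=[e]+T^\delta u$ with $u\equiv0$ modulo $p$. Expanding $f$ at $[e]$ gives
\[u=pT^{-2\delta}a+pT^{-\delta}Ju+Q(u).\]
Here $a$, $J$ and $Q$ have coefficients in $W(\Oo_L^{perf})$, and $Q$ has no constant or linear terms. Put $g(n)=2n\delta$. Iterating from $u=0$ shows that $|u|_g\leq0$. Thus $|\tilde e|_g\leq0$. Moreover $T^{-\delta}f'(\tilde e)$ has $|\cdot|_g\leq0$ and is congruent to $1$ modulo $p$. Differentiating $f(\tilde e)=0$ gives $|\theta_i\tilde e|_g\leq\delta$.

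Now let $z\in W(L^{perf})$ satisfy $|z|_g\leq b$. Its reduction is $\sum c_je_j$, where $c_j=\operatorname{Tr}(\bar ze_j^*)\in K^{perf}$ has degree at most $b+\delta$. The element $(z-\sum[c_j]\tilde e_j)/p$ has $|\cdot|_g\leq b+3\delta$. Repeating this step, we obtain
\[[y]=\sum_jC_j\tilde e_j,\qquad C_j\in W(K^{perf}),\qquad\deg_lC_j\leq\deg y+(3l+1)\delta.\]
Then $\pr[y]=\sum\pr(C_j)\tilde e_j$, and both bounds follow.
\end{proof}

Let $\rho:\pi_1(\Aff^m)\to GL_d(\Z_p)$. Let $K_j/K$ be cut out by $\rho$ modulo $p^{j+1}$, and put
\[\Delta_n=3\max_{j\leq n}\,(n-j+1)\lceil\delta(K_j/K)\rceil.\]

\begin{corollary}\label{psibound}
Suppose that $z\in S$ is fixed modulo $p^{j+1}$ by $G_{K_j}$, for every $j$. Then both $\psi^Nz$ and $\theta_i\psi^Nz$ satisfy $\deg_n\leq p^{-N}\deg_nz+\Delta_n$.
\end{corollary}
\begin{proof}
We have $z=\sum p^j[y_j]$ with $y_j\in K_j^{perf}$, and $\psi^Nz=\sum p^j\pr[y_j^{1/p^N}]$.
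\end{proof}

\subsection{A basis with small periods}

\begin{proposition}\label{descent}
If $\mu_n(\eta^*\rho)\preceq h$, then $D(\rho)$ has an $h$-model on $\Aff^m$.
\end{proposition}
\begin{proof}
By Lemma \ref{generic}(a) and Corollary \ref{growth}(c) we have $\Delta_n\preceq h$. The lattice of $D(\rho)$ is free over $R$. Choose a basis, with period matrix $Y\in GL_d(S)$ and Frobenius matrix $A=Y^{-1}\sigma Y\in GL_d(R)$. Choose a polynomial matrix $A_0\equiv A$ modulo $p$. Define a $\sigma^{-1}$-linear operator on $M_d(R)$ by
\[\Psi(Z)=\psi(A^{-1}ZA_0).\]
Then $\Psi(1)\equiv1$ modulo $p$. Since $Y=\sigma(Y)A^{-1}$, we have
\begin{equation}\label{iterate}
Y\,\Psi^N(Z)=\psi^N\big(YZA_0\,\sigma(A_0)\cdots\sigma^{N-1}(A_0)\big).
\end{equation}

For each $n$ there is a constant $c_n\geq0$ with $\deg_n\Psi Z\leq(\deg_nZ+c_n)/p$. So every orbit in $M_d(R/p^{n+1})$ enters the stable submodule $\{\deg_n\leq c_n\}$, which has finite length over $W$. By Fitting's lemma,
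\[M_d(R/p^{n+1})=\Lambda_n\oplus\Lambda_n',\]
where $\Lambda_n$ has finite length, $\Psi$ is bijective on $\Lambda_n$, and $\Psi$ is locally nilpotent on $\Lambda'_n$. These decompositions are compatible with reduction. Let $Z\in M_d(R)$ be the limit of the components of $1$ in the $\Lambda_n$. Then $Z\equiv1$ modulo $p$. So $Y'=YZ$ is the period matrix of another basis over $R$.

Fix $n$. For each $N$ we have $Z\equiv\Psi^N(Z_N)$ modulo $p^{n+1}$, where $Z_N$ lifts an element of $\Lambda_n$. In particular $\deg_nZ_N\leq c_n$. Apply (\ref{iterate}) to $Z_N$. The argument of $\psi^N$ is fixed modulo $p^{j+1}$ by $G_{K_j}$, and its $\deg_n$ is at most $\deg_nY+c_n+p^N\deg A_0$. Corollary \ref{psibound} with $N\to\infty$ gives
\[\deg_nY',\ \deg_n\theta_iY'\ \leq\ \deg A_0+\Delta_n.\]
By Lemma \ref{ringlemma}(a) also $\deg_nY'^{-1}\preceq h$. So the Frobenius matrix $Y'^{-1}\sigma Y'$, its inverse, and the connection matrices $x_i^{-1}Y'^{-1}\theta_iY'$ all satisfy $\deg_n\preceq h$. Their entries lie in $R$, hence in $R^h$.
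\end{proof}

\section{Proofs of Theorems \ref{local} and \ref{global}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{global}]
Clearly (2) implies (1), and (4) implies (3). Proposition \ref{pullback} and Corollary \ref{growth}(a) show that (1) implies (3).

Condition (3) is preserved by pullback. It is also preserved by finite \'etale direct image, because by (\ref{change}) we may extend an arc until the cover splits over it. So if (3) holds, then for any pullback of $\rho$ to a connected smooth affine variety, it holds for $\rho^\sharp$. By Proposition \ref{descent}, $D(\rho^\sharp)$ has an $h$-model. Propositions \ref{pullback} and \ref{ff} then give (2).

It remains to show that (3) implies (5) and that (5) implies (4). By \cite[Theorem 1]{KedCovers}, each closed point of $X$ has a neighbourhood $U\subset X$ of the form $f^{-1}(\Aff^m)$, where $f:\bar X\to\mathbb P^m$ is finite and is \'etale over $\Aff^m$. Put $\rho_f=f_*(\rho|_U)$ and consider the condition
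\[\mu_n(\eta^*\rho_f)\preceq h.\tag{$*_f$}\]
We have seen that (3) implies $(*_f)$.

We claim that $(*_f)$ is equivalent to (5). For a prime divisor $E$ of $\bar X$, let $\delta_n(E)\geq0$ be the different of $\bar X_n\to\bar X$ at $E$, normalized on $\bar X$. It vanishes if $E$ meets $X$. The Hurwitz formula reads
\[\kappa_n=(K_{\bar X}\cdot\mathcal L^{m-1})+\sum_E\delta_n(E)\,(E\cdot\mathcal L^{m-1}).\]
So (5) says that $\delta_n(E)\preceq h$ for all $E$ above the hyperplane at infinity. The field $K_n$ attached to $\rho_f$ is a compositum of at most $\deg f$ fields. These are the completions of $k(\bar X_n)$ above such divisors $E$, and every $E$ occurs. By transitivity and subadditivity of differents, (5) is equivalent to $\delta(K_n/K)\preceq h$. By Lemma \ref{generic}(a), this is $(*_f)$.

Assume (5). Cover $X$ by finitely many $U_j=f_j^{-1}(\Aff^m)$, and let $D_j$ be the pullback under $f_j$ of the hyperplane at infinity. The scheme $\bigcap D_j$ is supported on $\bar X-X$. So there is a constant $C$ such that every arc $\gamma$ meets some $D_j$ with multiplicity at most $C\hgt(\gamma)$. Since $\rho|_{U_j}$ is a summand of $f_j^*\rho_{f_j}$, Lemma \ref{generic}(b) gives
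\[\mu_n(\gamma^*\rho)\leq C\hgt(\gamma)\big(\mu_n(\eta^*\rho_{f_j})+1\big).\]
This proves (4).

To deduce $(*_f)$ we needed (3) only for arcs through the generic point of $X$. After a finite normal extension, such an arc lifts along any dominant morphism. With (\ref{change}), this proves the claim about dominant morphisms. The equivalence of categories follows from (2) and Proposition \ref{ff}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Corollary \ref{growth}(a) and Proposition \ref{ff}, we need only construct a model when $\mu_n(\rho)\preceq h$. By the Katz--Gabber theorem \cite[Theorem 1.4.1]{Katz3}, $\rho$ extends to a representation of $\pi_1(\mathbb G_m)$ that is tame at $T=\infty$. By (\ref{diff}) this extension satisfies condition (5) of Theorem \ref{global}. So it has an $h$-model, which we pull back to $\Spec F$.
\end{proof}

\section{Proof of Theorem \ref{one}}\label{sectionone}

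\subsection{Parts (a) and (c)}
Part (a) and the last claim of (c) are local on $X$. So we may assume that $\Omega^1$ and the lattice of $M$ are free. The Frobenius matrix $A$ and the matrix of connection forms $\Gamma$ satisfy
\[\Gamma=-dA\,A^{-1}+A\,\sigma^*(\Gamma)A^{-1},\]
and $\sigma^*$ is divisible by $p$ on $\Omega^1$. In (a), Lemma \ref{bases} lets us take $A\in GL_d(R^r)$. Then $\Gamma$ is defined over $R^r$ by Corollary \ref{expand}.

For the first claim of (c) take $A=1+p^2x$ on $\Aff^1$. By Proposition \ref{formula} we have $\mu_n=p^{n-2}$ at infinity for $n\geq2$.

For the last claim, let $e$ be a basis of the lattice with Frobenius matrix $A$. Choose $B_j\in GL_d(R^\dagger)$ converging to $A$. The limits
\[e_j=\lim_{l\to\infty}\phi^l(e)\,\sigma^{l-1}(B_{j+l-1})^{-1}\cdots\sigma(B_{j+1})^{-1}B_j^{-1}\]
exist and are bases, with $\phi(e_{j+1})=e_jB_j$. Their connection matrices satisfy
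\[\Gamma_j=-dB_j\,B_j^{-1}+B_j\,\sigma^*(\Gamma_{j+1})B_j^{-1}.\]
In the global case, lift this system to $P^\dagger$. It has the form of Lemma \ref{recursion} with $q=p$, and $Q_j$ depends only on $B_j$. By repeating each term of the sequence $B_j$ often enough, we can arrange $C_j=O(j+1)$. Then $\Gamma_0$ has decay $O((n+1)p^n)$, so it is defined over $R^r$ for every $r>1$. On the other hand, Proposition \ref{formula} gives representations whose breaks grow as fast as we like. So (b) fails for every $r>1$.

\subsection{Part (b)}
We use Frobenius antecedents, in the manner of Christol and Dwork \cite{CD}. A descent of the connection pulls back along any lifted arc. By Theorems \ref{local} and \ref{global} and by (\ref{change}), we may therefore work in the setting of Section \ref{normal}. We must show that $\mu_n=O(p^n)$ if $r=1$, and that $\mu_n=0$ if $r<1$. Enlarging $r$, assume $r\geq1/2$, and put $q=p^r$.

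Let $Y,A,\Gamma$ belong to a normal basis, and put $\mathcal G=1+p^2M_d(W\ang x)$. By Lemma \ref{bases} there is $U\equiv1$ modulo $p^2$ such that the connection matrix
\[\Gamma_U=U^{-1}\Gamma U+U^{-1}\theta U\]
of $YU$ is defined over $\E^r$. Successive approximation factors $U$ as $U_-U_+$, with $U_-\in\mathcal G$ and $U_+\in GL_d(W[[T]])$. So we may assume $U\in\mathcal G$. For all $U\in\mathcal G$ the matrix $\Gamma_U$ lies in $p^2M_d(W\ang x)$.

\begin{lemma}\label{antecedent}
Let $U\in\mathcal G$ and $\lambda>0$, with $\deg_n\Gamma_U\leq\lambda q^n$ for all $n$. Define $U'\in\mathcal G$ by $U'^{-1}=\psi(U^{-1}A)$. Then $\deg_n\Gamma_{U'}\leq(q/p)\lambda q^n$ for all $n$.
\end{lemma}
\begin{proof}
Put $g(0)=g(1)=0$ and $g(n)=\lambda q^n$ for $n\geq2$. This is superadditive because $q^2\geq2$, and $|\Gamma_U|_g\leq0$.

We first find $H\in\mathcal G$ with $\psi H=1$ and $|H|_g\leq0$ such that $\Gamma_{UH}$ is a series in $x^p$. Start with $H=1$. Suppose that the terms of $\Gamma_{UH}$ with exponent prime to $p$ add up to $p^nC$, with $n\geq2$. Then $\deg_0C\leq g(n)$. Choose a polynomial matrix $Z$ of degree at most $g(n)$, with exponents prime to $p$, such that $\theta Z\equiv-C$ modulo $p$. Replacing $H$ by $H+p^nZ$ changes $\Gamma_{UH}$ by $p^n\theta Z$ modulo $p^{n+1}$. In the limit we obtain $H$, and $|\Gamma_{UH}|_g\leq0$.

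Write $YUH=\sum_{a=0}^{p-1}X_a$ with $X_a=x^a\sigma(Y_a)$. Since $\Gamma_{UH}$ is a series in $x^p$, each term satisfies $\theta X_a=X_a\Gamma_{UH}$. That is,
\[aX_a=X_a\Gamma_{UH}-px^a\sigma(\theta Y_a).\]
For $a\neq0$ this makes $X_a$ divisible by every power of $p$. Hence $YUH=\sigma(YU'')$, with $U''=\psi(A^{-1}UH)$. Applying $\psi$ to $H=U^{-1}A\,\sigma(U'')$ shows that $U''=U'$. Thus $\Gamma_{UH}=p\sigma(\Gamma_{U'})$, and $\deg_n\Gamma_{U'}\leq g(n+1)/p$.
\end{proof}

Let $U_j$ be the result of applying the lemma $j$ times. The operator $Z\mapsto\psi(ZA)$ preserves $M_d(W)$, because $\psi A=1$. On $M_d(W\ang x)/M_d(W)$ it agrees with $\psi$ modulo $p$. So on this quotient it is locally nilpotent modulo $p$, and hence modulo $p^{n+1}$. Therefore $U_j$ is constant modulo $p^{n+1}$ for large $j$. For such $j$,
\[\deg_n\Gamma=\deg_n\Gamma_{U_j}\leq(q/p)^j\lambda q^n.\]
Proposition \ref{formula} gives $\mu_n\leq\lambda p^n$ if $r=1$, and $\mu_n=0$ if $r<1$. \qed

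\section{$F$-isocrystals with integral slopes}\label{sectionslopes}

\subsection{Proof of Theorem \ref{slopes}}
The functor $M\mapsto M^\sharp$ respects slope filtrations. So, as in Proposition \ref{ff} and Theorem \ref{global}, it suffices to prove the theorem for the standard lifts. Then $M$ has a basis in which Frobenius is block upper triangular. Its diagonal blocks are $p^{s_j}A_j$, with $A_j$ invertible over $R$ and $s_1<\dots<s_l$. By rescaling the blocks of the basis, we can make the other entries as divisible by $p$ as we wish.

\emph{Step 1: an $r$-model $M^r$ inherits the slope filtration.} This follows the idea of \cite{DS,KM2}, where overconvergent objects are treated. Twist so that $s_1=0$. By Lemma \ref{bases}, $M^r$ has a basis with Frobenius matrix
\[\begin{pmatrix}a&p^2b\\p^2c&pd\end{pmatrix},\]
where $a,b,c,d,a^{-1}$ are defined over $R^r$. In this basis the unit-root part is spanned by the columns of $\binom1z$, for a matrix $z$ over $R$. Its stability under $\phi$ says that
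\[z=\big(p^2c+d\,(p\sigma z)-(pz)\,b\,(p\sigma z)\big)a^{-1}.\]
By Corollary \ref{expand}, $z$ is defined over $R^r$. Pass to the quotient and repeat. Thus the graded pieces have $r$-models, and $\rho_j\in\Rep^r$ for all $j$.

\emph{Step 2: morphisms preserve $r$-models.} We show that $v\in M$ and $\phi v-v\in M^r$ imply $v\in M^r$. Applied to $\operatorname{Hom}(M,M')$, this proves the claim. By Step 1 we may assume that $M$ has a single slope $s$. After scaling $v$, the hypothesis reads $p^sA\sigma z-z=a$, with $z$ over $R$ and $a,A^{\pm1}$ over $R^r$. If $s\geq1$, apply Corollary \ref{expand}. If $s\leq0$, apply Lemma \ref{contract} to $z=\psi(p^{-s}A^{-1}(z+a))$.

\emph{Step 3: existence.} Assume that all the $\rho_j$ lie in $\Rep^r$. Let $M''$ be the last graded piece and let $M'$ be the kernel of $M\to M''$. By induction on $l$, both have $r$-models. So $N=\operatorname{Hom}(M'',M')$ has an $r$-model $N^r$, and its slopes are at most $-1$. Write $\nabla_i=\nabla(\theta_i)$. By Step 1 and rescaling, $N^r$ has a basis in which the $\nabla_i$ are integral and the inverse of the Frobenius matrix is $pB$, with $B$ over $R^r$. We have $N=\bigoplus x^\alpha\phi(N)$, and likewise for $N^r$. Define $\psi_N(\sum x^\alpha\phi v_\alpha)=v_0$. In coordinates, $\psi_N(z)=p\,\psi(Bz)$.

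Choose a linear section $\iota:M''\to M$. The elements $a=\phi\iota-\iota$ and $w_i=\nabla_i\iota$ of $N$ satisfy
\begin{equation}\label{ext}
\nabla_ia=p\phi(w_i)-w_i.
\end{equation}
Replacing $\iota$ by $\iota+b$ changes $\psi_Na$ by $(1-\psi_N)b$, and $1-\psi_N$ is bijective. So we may assume $\psi_Na=0$. Then $a=\sum_{\alpha\neq0}x^\alpha\phi(a_\alpha)$ and
\[\nabla_ia=\sum_{\alpha\neq0}x^\alpha\phi\big((\alpha_i+p\nabla_i)a_\alpha\big).\]
Applying $\psi_N$ to (\ref{ext}) gives $w_i=\psi(Bw_i)$. By Lemma \ref{contract}, $w_i\in N^r$. Then (\ref{ext}) shows that $(\alpha_i+p\nabla_i)a_\alpha\in N^r$ for all $i$ and $\alpha$.

Given $\alpha\neq0$, choose $i$ with $\alpha_i\neq0$. For suitable gauges $g$, the operator $\nabla_i$ raises $|\cdot|_g$ by at most a constant $c$. So the geometric series inverting $\alpha_i+p\nabla_i$ adds at most $cn$ to a bound of the form $\deg_n\leq c'+g(n)$. Hence $a_\alpha\in N^r$, and so $a\in N^r$. Therefore $M'^r\oplus\iota(M''^r)$ is an $r$-model of $M$. \qed

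\subsection{The hypotheses are needed}\label{counter}
Let $r<1$. The first cohomology of the universal elliptic curve over the ordinary locus of a modular curve is overconvergent, with slopes $0$ and $1$. Its unit-root part has infinite monodromy at the supersingular points \cite{Igusa}. By Corollary \ref{growth}(b), that representation does not lie in $\Rep^r$.

For half-integral slopes, work on $\Aff^1$. Let $N$ be the constant $F$-isocrystal with Frobenius matrix $\left(\begin{smallmatrix}0&1/p\\1&0\end{smallmatrix}\right)$, which has slope $-1/2$. Since $\operatorname{End}N$ is unit-root, the obvious $r$-model $N^r$ is the only one, by Proposition \ref{ff}. Choose $a\in N$ that involves only exponents prime to $p$ and lies in no $N^r$. Define $M=N\oplus R[1/p]\,\iota$ by
\[\phi\iota=\iota+a,\qquad\nabla_\theta\iota=-\sum_{j\geq0}(p\phi)^j(\theta a).\]
This is an $F$-isocrystal whose graded pieces are constant.

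Suppose that $M$ has an $r$-model $M^r$. We may assume $r\geq2$. Step 1 then applies to $p\phi^2$, by the last part of Corollary \ref{expand}. So $M^r\cap N=N^r$, and $M^r$ contains $\iota+b$ for some $b\in N$. Thus $a+\phi b-b\in N^r$. Applying $\psi_N$ gives $b-\psi_Nb\in N^r$, so $b\in N^r$ by Lemma \ref{contract}. Then $a\in N^r$, a contradiction.

\end{document}
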